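\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\rm mix}}
\newcommand{\Tr}{T_{\rm rel}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title[Critical Swendsen-Wang dynamics on expanders]{The Exponent 1/4 for Critical Swendsen-Wang Dynamics on Expanders and Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

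\begin{abstract}
The Swendsen-Wang dynamics samples the Ising model by resampling whole clusters of spins. Long, Nachmias, Ning and Peres proved that its critical mixing time on the complete graph has order $n^{1/4}$. We prove that on a random $d$-regular graph, for every $d\geq 3$, the critical mixing time is also $\Theta(n^{1/4})$ with high probability. The upper bound holds on every regular expander, of any degree, at all inverse temperatures up to and including the tree uniqueness threshold. This confirms, for these graphs and temperatures, the $O(n^{1/4})$ bound conjectured by Peres.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Markov chains that update one spin at a time slow down near the critical temperature of the Ising model. Swendsen and Wang \cite{SW} designed their cluster dynamics (SW) to reduce this slowdown. How much of it remains is known exactly on the complete graph, where Long, Nachmias, Ning and Peres \cite{LNNP} showed that the critical mixing time is $\Theta(n^{1/4})$. Peres has conjectured that $O(n^{1/4})$ steps suffice on every graph with $n$ vertices (see \cite{BCV} and \cite{GJ}). Guo and Jerrum \cite{GJ} gave the first polynomial bound for all graphs. They analyzed the single-edge random cluster dynamics and applied a comparison theorem of Ullrich \cite{U}. Feng, Guo and Zhang \cite{FGZ} recently reduced the bound for the single-edge chain to $O(nm\log m)$ on graphs with $m$ edges.

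On graphs of maximum degree $d$, the chain is well understood strictly below the tree uniqueness threshold $\beta_c=\artanh(1/(d-1))$. In this range Blanca, Chen and Vigoda \cite{BCV} proved that the relaxation time is bounded, and Blanca, Caputo, Chen, Parisi, \v{S}tefankovi\v{c} and Vigoda \cite{BCCPSV} proved that the mixing time is $O(\log n)$.

This leaves the behavior at $\beta_c$, which is the critical point of the random $d$-regular graph. Prodromidis and Sly \cite{PS2} showed that the magnetization there has the same scaling as on the complete graph, so one expects the exponent $1/4$ to persist. Miao \cite[Appendix B]{Mi} obtained a lower bound of order $n^{1/8}$ for random cubic graphs, valid with probability bounded away from zero. The upper bounds that we know of are inherited from local chains, either the single-edge chain above or the Glauber dynamics \cite{CCYZ,PS1}, and are far larger than $n^{1/4}$. In this paper we close the gap from both sides. The critical mixing time on a random $d$-regular graph is $\Theta(n^{1/4})$, and the upper bound needs nothing from the graph except regularity and a spectral gap. We do not prove Peres's conjecture for general graphs, or for $\beta>\beta_c$.

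Our starting point is the mechanism found in \cite{LNNP}. One explores the large clusters of the percolation step and follows the exploration with a martingale. If these clusters have density $\theta$, then the rest of the graph is subcritical by an amount of order $\theta$, and the random signs of its clusters supply the noise that moves the chain. In \cite{LNNP} this is applied to the magnetization, which on the complete graph is a Markov chain. On other graphs it is not. We apply the mechanism to relative entropy instead, with a martingale whose coefficients are chosen as the exploration proceeds.

For comparison, the Glauber dynamics on the critical random $d$-regular graph needs $\Omega(n^{3/2})$ single-site updates \cite[Corollary 1.3]{PS2}. For fixed $d$ an SW step costs $\Theta(n)$ operations, so by our result SW mixes after $\Theta(n^{5/4})$ operations.

\section{Statement of the results}

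Let $G=(V,E)$ be a simple $d$-regular graph on $n$ vertices, with $d\geq3$. The Ising model at inverse temperature $\beta\geq0$ is the probability measure on $\{-1,1\}^V$ given by
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big).$$
We write $M=\sum_v\sigma_v$ and $\beta_c=\artanh(1/(d-1))$. A step of the SW dynamics from $\sigma$ has two parts.
\begin{enumerate}
\item[1.] Open each edge whose endpoints have equal spins with probability $1-e^{-2\beta}$, independently. Let $\omega$ be the set of open edges. The components of $(V,\omega)$ are called {\em clusters}.
\item[2.] Give the clusters independent uniform spins.
\end{enumerate}
The transition matrix $P$ is reversible with respect to $\mu$ and positive semidefinite. The mixing time $\Tm$ is the least $k$ such that $\|P^k(\sigma,\cdot)-\mu\|_{\rm TV}\leq1/4$ for all $\sigma$. The relaxation time $\Tr$ is the inverse of the spectral gap of $P$.

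\begin{theorem}\label{thm:random}
Fix $d\geq3$, let $G$ be a uniformly chosen $d$-regular graph on $n$ vertices, and let $\beta=\beta_c$. There are constants $c,C>0$, depending only on $d$, such that with probability tending to $1$ both $\Tm$ and $\Tr$ lie in $[cn^{1/4},Cn^{1/4}]$.
\end{theorem}

In particular the chain has no cutoff \cite[Proposition 18.4]{LP}. Theorem \ref{thm:random} follows from a deterministic statement. For $\lambda\in(0,1]$, call $G$ a {\em $\lambda$-expander} if the second largest eigenvalue of its adjacency matrix is at most $(1-\lambda)d$.

\begin{theorem}\label{thm:expander}
For each $\lambda\in(0,1]$ there are constants $c,C>0$ such that for every $d\geq3$, every $d$-regular $\lambda$-expander on $n$ vertices and every $\beta\in[0,\beta_c]$,
\begin{enumerate}
\item[(i)] $\Tm\leq Cn^{1/4}$,
\item[(ii)] $\Tr\geq c\,n^{-11/4}\Var_\mu(M^2)$.
\end{enumerate}
\end{theorem}

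The constants do not depend on the degree. The complete graph with percolation parameter $2/n$ has $\lambda=1$ and $\tanh\beta=1/d$, so part (i) contains the critical upper bound of \cite{LNNP}.

\subsection{An entropy estimate}
Most of the paper is devoted to the following one-step inequality. Here $\KL$ denotes relative entropy.

\begin{theorem}\label{thm:entropy}
For each $\lambda\in(0,1]$ there are $c>0$ and $n_0$ such that the following holds in the setting of Theorem \ref{thm:expander} when $n\geq n_0$. If $\nu$ is a probability measure on $\{-1,1\}^V$ with $H=\KL(\nu\,\|\,\mu)\geq1/8$, then
$$\KL(\nu P\,\|\,\mu)\leq H\Big(1-c\min\big\{(H/n)^{1/4},\,n^{-1/8}\big\}\Big).$$
\end{theorem}

The rate of contraction improves as the entropy grows. This is why no logarithm appears in Theorem \ref{thm:expander}.

\section{Entropy preliminaries}

From now on $G$ is a $\lambda$-expander and $0<\beta\leq\beta_c$, the case $\beta=0$ being trivial. The positive constants $c,C,n_0$ depend only on $\lambda$ and may change from line to line. We often use that $\beta_cd\leq2$, $\tanh\beta_c\leq1/2$ and $d\tanh\beta_c\leq3/2$.

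We run the percolation step in continuous time. Draw $\sigma$ from a measure $\nu$. Each edge whose endpoints have equal spins {\em rings} at the times of an independent Poisson process of rate $2\beta$ on $[0,1]$, and $\omega$ is the set of edges that ring at least once. Let $Y_s$ record the rings up to time $s$, together with the spins at the endpoints of the edges that have rung by then. We write $\PP_\nu$ and $\E_\nu$ for the joint law of $\sigma$, the rings, and any further independent randomness. Under $\PP_\mu$ the pair $(\sigma,\omega)$ is the Edwards-Sokal coupling \cite{ES}. In particular the clusters have independent uniform spins given $\omega$.

Fix $\nu$ and put $H=\KL(\nu\,\|\,\mu)$. For a random variable or $\sigma$-field $Z$, let $\Ent(Z)$ be the relative entropy of its law under $\PP_\nu$ with respect to its law under $\PP_\mu$. It can only increase when $Z$ is refined. The density $d\PP_\nu/d\PP_\mu$ depends only on $\sigma$. Hence, by the chain rule, $H-\Ent(Z)$ is the expected relative entropy between the two conditional laws given $Z$, whether we take the laws of $\sigma$ alone or of all the variables. Put
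$$D=H-\Ent(\omega),\qquad H_s=H-\Ent(Y_s).$$
The next state of the chain is generated from $\omega$, and $Y_1$ determines $\omega$. Therefore
\begin{equation}\label{eq:DH}
\KL(\nu P\,\|\,\mu)\leq H-D,\qquad H_s\leq H_0=H,\qquad H_1\leq D.
\end{equation}

\begin{lemma}\label{lem:DV}
Let $R$ be a bounded random variable and let $\F$ be a $\sigma$-field for which $Y_s$ is measurable.
\begin{enumerate}
\item[(i)] $\E_\nu R\leq H_s+\E_\nu\log\E_\mu[e^R\mid\F]$.
\item[(ii)] If $\log\E_\mu[e^{zR}\mid\F]\leq z^2B$ for all $z>0$, where $B\geq 0$ is $\F$-measurable, then $\E_\nu R\leq2\sqrt{H_s\,\E_\nu B}$.
\item[(iii)] If $\E_\mu e^R\leq2$, then $\E_\nu R_+\leq H+\log3$.
\end{enumerate}
\end{lemma}

\pf{Proof} Part (i) is the variational inequality for relative entropy, applied conditionally on $\F$, together with $H-\Ent(\F)\leq H_s$. For (ii), apply (i) to $zR$ and optimize over $z$. For (iii), apply (i) to $R_+$ with $s=0$ and $\F$ trivial. \qed

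\section{Outline of the proof of Theorem \ref{thm:expander}}

This section is informal, and the proofs do not rely on it.

\subsection{The upper bound}
We must show that $D$ is not much smaller than $(H/n)^{1/4}H$. We follow $H_s$ as it falls from $H$ to at most $D$. Chen, Ju, Miao, Yin and Zhang \cite{CJMYZ} viewed the gradual disclosure of open edges as a localization scheme in the sense of Chen and Eldan \cite{CE}. Our version also discloses the spins of these edges. As a result, given $Y_s$, the measure $\mu$ is an Ising model with boundary fields at the subcritical value $(1-s)\beta$. The rate at which $H_s$ falls is controlled by the differences between the two-spin marginals of $\nu$ and $\mu$ given $Y_s$.

To bound these differences, take a test function $f$ and explore the clusters that contain a ring before time $s$. During the exploration we add martingale increments to $f$, chosen so that its conditional $\mu$-mean never changes. Each closed boundary edge leaves behind a term that is linear in the spin at its outer endpoint. The main point is that the coefficients of these terms stay bounded along {\em every} history (Lemma \ref{lem:max}). This is what lets us use the construction under an arbitrary $\nu$.

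At the end, the bias of $f$ has been transferred to a sum of cluster signs, whose bias is controlled by $D$. The explored set has density about $\theta=\sqrt s$, and we arrive at a bound of the form $-\frac{d}{ds}H_s\leq (H/s)(D/\theta H)^{1/4}$, up to constants and harmless terms. A quartic moment estimate shows that little entropy is lost before a time of order $\sqrt{H/n}$. At that time $\theta$ has order $(H/n)^{1/4}$, which gives Theorem \ref{thm:entropy}.

\subsection{The lower bound}
Removing a cluster of size $k$ from an expander leaves an Ising model with susceptibility $O(n/k)$. For $k$ of order $n^{3/4}$, one SW step therefore changes $|M|$ by about $n^{5/8}$, as in \cite{LNNP}. We make this precise by using $M^2$ as a test function for the spectral gap.

\section{Ising model estimates}

A {\em system} consists of a set $U\subset V$, a number $\beta'\in(0,\beta_c]$ and a field $h\in\mathbb{R}^U$. We write $\av{\cdot}$ or $\av{\cdot}_h$ for expectation under the measure on $\{-1,1\}^U$ proportional to
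$$\exp\Big(\beta'\sum_{uv\in E:\ u,v\in U}\sigma_u\sigma_v+h\cdot\sigma\Big).$$
The {\em boundary edges} are the edges between $U$ and $V\setminus U$. Put
$$t=\tanh\beta',\qquad \kappa=1-(d-1)t\geq0,\qquad j_y=t\cdot\#\{\text{boundary edges at }y\}\quad(y\in U).$$
Let $\Gamma(x,y)$ be the sum of $t^{|\gamma|}$ over the non-backtracking walks $\gamma$ in $U$ from $x$ to $y$, where $|\gamma|\geq 0$ is the length. The {\em influence} of $x\in U$ on a function $f$ is
$$I_x(f)=\tfrac12\big(\av{f\mid\sigma_x=1}-\av{f\mid\sigma_x=-1}\big)=\frac{\Cov(f,\sigma_x)}{1-\av{\sigma_x}^2}.$$
We say that $f$ is {\em dominated} by $a\in[0,\infty)^U$ if, for each $y$, flipping $\sigma_y$ changes $f$ by at most $2a_y$. In that case both functions $a\cdot\sigma\pm f$ are increasing, so the FKG inequality gives
\begin{equation}\label{eq:dom}
|I_x(f)|\leq I_x(a\cdot\sigma).
\end{equation}

\begin{lemma}\label{lem:green}
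Consider any system, put $k=n-|U|$, and assume that $\kappa>0$ or $k>0$.
\begin{enumerate}
\item[(i)] $0\leq\Cov(\sigma_x,\sigma_y)\leq I_x(\sigma_y)\leq\Gamma(x,y)$ for all $x,y\in U$.
\item[(ii)] $\Gamma(\kappa\one+j)=(1+t)\one$, and $j^T\Gamma j\leq3k$.
\item[(iii)] If $\kappa>0$, then $a^T\Gamma a\leq C\sum_ya_y^2+C(\sum_ya_y)^2/(\kappa n)$ for all $a$.
\item[(iv)] If $k>0$, then $a^T\Gamma a\leq C(n/k)\sum_ya_y^2$ for all $a$, and each row sum of $\Gamma$ is at most $C(n/k)\log n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:mgf}
In any system, if $f$ is dominated by $a$, then
$$\log\big\langle e^{f-\av f}\big\rangle\leq\min\Big\{2a^T\Gamma a,\ C\sum_ya_y^{4/3}\Big\}.$$
\end{lemma}

The last lemma concerns {\em boundary systems}. In such a system each boundary edge is either {\em active} or {\em neutral}. Each active edge carries a sign, and $h_y$ is $\beta'$ times the sum of the signs of the active edges at $y$.

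\begin{lemma}\label{lem:max}
In a boundary system, let $e$ be a neutral edge with endpoint $x\in U$. Put $m=\av{\sigma_x}$ and
$$a_y=\kappa+t\cdot\#\{\text{\rm neutral edges at $y$ other than $e$}\}.$$
Then
$$I_x(a\cdot\sigma)\leq\frac{1-t|m|}{1+|m|}.$$
\end{lemma}

Part (i) of Lemma \ref{lem:green} is a standard consequence of Weitz's recursion \cite{W}. See \cite{CLV}, and see \cite{BGJ} for its use at criticality with non-backtracking walks. The exponent $4/3$ in Lemma \ref{lem:mgf} corresponds to the mean field bound $h^{1/3}$ on the magnetization in a field $h$. Pei \cite{Pei} uses a small field in a related way to bound critical influences.

\subsection{Weitz's recursion}
Let $y_1,\ldots,y_r$ be the neighbors of $x$ in $U$. System $i$ is the system on $U\setminus\{x\}$ obtained by adding $\beta'$ to the field at $y_1,\ldots,y_{i-1}$ and $-\beta'$ to the field at $y_{i+1},\ldots,y_r$. Let $m_i$ be the mean of $\sigma_{y_i}$ in system $i$. Change the spin that $x$ shows to its neighbors from $-1$ to $1$, one neighbor at a time. The $i$-th change multiplies the partition function by $(1+tm_i)/(1-tm_i)$. Hence
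\begin{equation}\label{eq:weitz}
\artanh\av{\sigma_x}=h_x+\sum_{i=1}^r\artanh(tm_i).
\end{equation}
The derivative of $\artanh\av{\sigma_x}_{h+za}$ at $z=0$ is $I_x(a\cdot\sigma)$. Differentiating \eqref{eq:weitz} therefore gives
\begin{equation}\label{eq:dweitz}
I_x(a\cdot\sigma)=a_x+\sum_{i=1}^r\frac{t(1-m_i^2)}{1-t^2m_i^2}\,I^{(i)}_{y_i}(a\cdot\sigma),
\end{equation}
where $I^{(i)}$ is the influence in system $i$, with $a$ restricted to $U\setminus\{x\}$.

\subsection{Proofs of the estimates}

\pf{Proof of Lemma \ref{lem:green}} The fractions in \eqref{eq:dweitz} lie in $[0,t]$. By induction on $|U|$, the influence $I_x(\sigma_y)$ is nonnegative and at most the sum of $t^{|\gamma|}$ over the self-avoiding paths in $U$ from $x$ to $y$. This proves (i).

Let $A_U$, $D_U$ and $L_U=D_U-A_U$ be the adjacency, degree and Laplacian matrices of the graph induced on $U$. The matrices $B_\ell$ that count non-backtracking walks of length $\ell$ satisfy $B_0=I$, $B_1=A_U$, $B_2=A_U^2-D_U$ and $B_{\ell+1}=A_UB_\ell-(D_U-I)B_{\ell-1}$ for $\ell\geq2$. When $\kappa>0$ the series for $\Gamma$ converges, and we get the classical identity
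$$\big(I-tA_U+t^2(D_U-I)\big)\Gamma=(1-t^2)I.$$
Since $G$ is $d$-regular, this can be rewritten as
\begin{equation}\label{eq:Q}
\Gamma=(1+t)Q^{-1},\qquad Q=\kappa I+\frac{t}{1-t}L_U+{\rm diag}(j).
\end{equation}
Extend $g\in\mathbb{R}^U$ by zero to $V$, and let $\bar g$ be its average over $V$. As $\kappa+td\lambda\geq\lambda$,
\begin{equation}\label{eq:Qlower}
g^TQg\geq\kappa\sum_{v}g_v^2+t\sum_{uv\in E}(g_u-g_v)^2\geq\lambda\sum_{v\in V}(g_v-\bar g)^2+\kappa n\bar g^2.
\end{equation}
By Cauchy-Schwarz, $\sum_{v\in V}(g_v-\bar g)^2\geq(k/n)\sum_vg_v^2$. So all eigenvalues of $Q$ are at least $\lambda k/n$. In particular \eqref{eq:Q} extends to the case $\kappa=0$, $k>0$ by monotone convergence in $t$.

We have $Q\one=\kappa\one+j$, which is the first claim in (ii). The entries of $\Gamma$ are nonnegative, so $j^T\Gamma j\leq(1+t)\sum_yj_y\leq(1+t)tdk\leq3k$. Part (iii) follows from \eqref{eq:Qlower} and $a^TQ^{-1}a=\sup_g(2a\cdot g-g^TQg)$. The first claim in (iv) follows from the eigenvalue bound. For the second, $e^{-zQ}$ is substochastic for $z\geq0$, so its row sums are at most $\min\{1,\sqrt n\,e^{-z\lambda k/n}\}$. Integrate this over $z$. \qed

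\pf{Proof of Lemma \ref{lem:mgf}} Put $\Psi=\av{a\cdot\sigma}_{h+a}-\av{a\cdot\sigma}_{h-a}$. For $z\in[0,1]$ let $\pi_z$ be the measure of the system tilted by $e^{zf}$. Its density with respect to $\av\cdot_{h+a}$ is decreasing, and its density with respect to $\av\cdot_{h-a}$ is increasing. By FKG, $\pi_z$ lies stochastically between these two measures. Now $f$ is the difference of the increasing functions $(a\cdot\sigma\pm f)/2$, whose sum is $a\cdot\sigma$. It follows that $\pi_z(f)-\pi_0(f)\leq\Psi$, and so
$$\log\big\langle e^{f-\av f}\big\rangle=\int_0^1\big(\pi_z(f)-\pi_0(f)\big)\,dz\leq\Psi.$$
The covariance bound of Lemma \ref{lem:green}(i), whose proof applies to every system, gives $\Psi=\int_{-1}^1\Var_{h+za}(a\cdot\sigma)\,dz\leq2a^T\Gamma a$.

For the other bound, let $\varphi(z)=\artanh(t\tanh z)$. This function is odd, increasing and bounded, and its derivative decreases with $|z|$. Thus $\varphi(z+\eta)-\varphi(z-\eta)\leq2\varphi(\eta)$ for $\eta\geq0$. Extend $a$ by zero to $V$. Monotone iteration from zero yields numbers $z_{uv}\geq0$, indexed by the directed edges of $G$, such that
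\begin{equation}\label{eq:fixed}
z_{uv}=a_v+\sum_{w\sim v,\ w\neq u}\varphi(z_{vw}).
\end{equation}
Let $\eta_x=\frac12(\artanh\av{\sigma_x}_{h+a}-\artanh\av{\sigma_x}_{h-a})\geq0$. We claim that for all $U$ and $h$,
\begin{equation}\label{eq:eta}
\eta_x\leq a_x+\sum_{y\sim x,\ y\in U}\varphi(z_{xy}).
\end{equation}
Indeed, by induction on $|U|$ and \eqref{eq:fixed}, the value of $\eta_{y_i}$ in system $i$ is at most $z_{xy_i}$. Then \eqref{eq:weitz} gives \eqref{eq:eta}.

Write $\xi_{uv}=\tanh z_{uv}$ and $\zeta_{uv}=\varphi(z_{uv})/t$. The power series of $\artanh$ and $t\leq1/2$ give $\xi\leq\zeta\leq4\xi/3$ and $z\geq\zeta+\xi^3/4$ on every directed edge. Multiply \eqref{eq:fixed} by $\zeta_{uv}$, sum over directed edges, and use $2\zeta_{uv}\zeta_{vw}\leq\zeta_{uv}^2+\zeta_{vw}^2$. We get
$$\sum\zeta_{uv}^2+\frac14\sum\xi_{uv}^4\leq\frac43\sum a_v\xi_{uv}+(d-1)t\sum\zeta_{uv}^2.$$
Since $(d-1)t\leq1$, H\"older's inequality gives $\sum\xi_{uv}^4\leq Cd\sum_va_v^{4/3}$. Finally, by \eqref{eq:eta}, H\"older's inequality and $td\leq3/2$,
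$$\Psi\leq2\sum_xa_x\min\{1,\eta_x\}\leq2\sum_xa_x^{4/3}+\frac{8t}3\sum_x\sum_{y\sim x}a_x\xi_{xy}\leq C\sum_xa_x^{4/3}.$$ \qed

\pf{Proof of Lemma \ref{lem:max}} Let $q(z)=(1-e^{-2|z|})/2$. This function is subadditive, and $q(\artanh m)=|m|/(1+|m|)$. The assertion of the lemma is therefore
$$I_x(a\cdot\sigma)\leq1-(1+t)\,q(\artanh m).$$
We use induction on $|U|$. System $i$ is a boundary system in which $xy_i$ is neutral and the other edges $xy_l$ are active. With $xy_i$ in the role of $e$, its weights $a_y$ are the same as ours. So the $i$-th term of the sum in \eqref{eq:dweitz} is at most
$$\frac{t(1-m_i^2)}{1-t^2m_i^2}\cdot\frac{1-t|m_i|}{1+|m_i|}=\frac{t(1-|m_i|)}{1+t|m_i|}=t-(1+t)\,q\big(\artanh(tm_i)\big).$$
Assign a number $z_{e'}$ to each edge $e'\neq e$ at $x$. It is $\artanh(tm_i)$ if $e'=xy_i$, it is $\pm\beta'$ according to the sign if $e'$ is active, and it is $0$ if $e'$ is neutral. By \eqref{eq:weitz} these $d-1$ numbers sum to $\artanh m$. The quantity $t-(1+t)q(z_{e'})$ equals $0$ for an active edge and $t$ for a neutral edge. Hence \eqref{eq:dweitz} gives
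$$I_x(a\cdot\sigma)\leq\kappa+\sum_{e'}\big(t-(1+t)q(z_{e'})\big)\leq\kappa+(d-1)t-(1+t)\,q(\artanh m).$$
Since $\kappa+(d-1)t=1$, this is the assertion. When $|U|=1$ the same computation applies with $r=0$. \qed

\section{The exploration process}

Fix $s\in(0,1)$ and put $\theta=\sqrt s$ and $\beta'=(1-s)\beta$. The numbers $t$, $\kappa$ and $j_y$ refer to this $\beta'$. The derivative of $\tanh$ is at least $3/4$ on $[0,\beta_c]$, so $t\leq(1-3s/4)\tanh\beta_c$ and
\begin{equation}\label{eq:kappa}
\kappa\geq s/2.
\end{equation}
Order the vertices and the edges. {\em Mark} each edge with probability $\theta^{5/4}/d$, independently of everything else. The marks serve to absorb the rare clusters that have many edges to the explored set.

The exploration maintains a set $K$ of vertices with known spins, and we write $U=V\setminus K$. It starts by revealing $Y_s$ and letting $K$ be the set of endpoints of the edges that rang by time $s$. An edge between $K$ and $U$ is active until it is queried, and neutral afterwards. There are two kinds of moves.
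\begin{itemize}
\item {\em Query.} If there is an active edge, reveal whether the first one is open. If it is, move its endpoint in $U$ to $K$.
\item {\em Seed.} If there is no active edge, then $K$ is a union of clusters. Either stop, or choose a vertex of $U$, called a seed, reveal its spin and move it to $K$.
\end{itemize}
We use two rules for choosing seeds. In the {\em full} exploration, the seed is the first vertex of $U$, and we stop when $U$ is empty. In the {\em partial} exploration, the seed is the first vertex of $U$ as long as $|K|<\theta n$. After that, we look one at a time at the marks of the edges between $K$ and $U$ that have not yet been looked at. When we find a marked edge, its endpoint in $U$ is the seed. We stop when no edge is left to look at. In both versions, the sequence of queried edges and seeds is determined by the rings and the marks.

Consider the likelihood of the history at any stage, as a function of $\sigma$. On configurations that agree with the known spins, it is proportional to
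$$\prod_{uv\in E}e^{-2\beta s\one\{\sigma_u=\sigma_v\}}\prod_{uv\text{ neutral}}e^{-2\beta'\one\{\sigma_u=\sigma_v\}}.$$
Thus, under $\PP_\mu$ and given the history, $\sigma_U$ is distributed as the boundary system with parameter $\beta'$ in which each active edge carries the spin of its endpoint in $K$. If there is no active edge, the field is zero, and the spins and open edges in $U$ form the Edwards-Sokal coupling of this system.

Let $\F$ be the history at the end of the exploration. For the final sets $K$ and $U$ define
$$X=|K|+\sum_{\C\subset U}j(\C)^2,\qquad j(\C)=\sum_{y\in\C}j_y,$$
where $\C$ ranges over clusters. In the full exploration $X=n$.

\begin{theorem}\label{thm:transfer}
Let $\Lambda\geq0$ be a bounded function of $Y_s$. Let $f$ be a bounded function of $(\sigma,Y_s)$ which, as a function of $\sigma$, is dominated by $\Lambda\one$. Then for either exploration,
$$\E_\nu\big[f-\E_\mu[f\mid Y_s]\big]\leq\E_\nu\big[f-\E_\mu[f\mid\F]\big]+\frac Cs\sqrt{D\,\E_\nu[\Lambda^2X]}.$$
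\end{theorem}

\begin{theorem}\label{thm:volume}
If $n\geq n_0$, $s\leq n^{-1/8}$ and $H\geq1/8$, then in the partial exploration
$$\E_\nu(X-C\theta n)_+\leq CH/\theta^3.$$
\end{theorem}

\subsection{The martingale: Proof of Theorem \ref{thm:transfer}}

Condition on $Y_s$, and suppose first that $\Lambda=\kappa$. We maintain a function of the form
\begin{equation}\label{eq:F}
F(\sigma)=f(\sigma)+\sum_{y\in U}b_y\sigma_y+\text{constant},
\end{equation}
whose coefficients are determined by the history, and which has two properties:
\begin{enumerate}
\item[(a)] the mean of $F$ under $\PP_\mu$, given the history, is zero;
\item[(b)] $|b_y|$ is at most $t$ times the number of neutral edges at $y$.
\end{enumerate}
Initially $F=f-\E_\mu[f\mid Y_s]$. When a vertex enters $K$, its linear term is absorbed into the constant. Looking at a mark does not change $F$.

\medskip\noindent{\em Queries.} Suppose that we query $e=ux$, with $u\in K$ and $x\in U$. Let $p'=1-e^{-2\beta'}$. We replace $F$ by
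\begin{equation}\label{eq:increment}
F+\frac{2\alpha}{p'}\big(\one\{e\in\omega\}-p'\one\{\sigma_x=\sigma_u\}\big),
\end{equation}
for a number $\alpha$ determined by the history. Given the history and $\sigma$, the added term has mean zero, both under $\PP_\mu$ and under $\PP_\nu$. So it suffices to arrange (a) when $e$ is closed, and (a) then also holds when $e$ is open.

Let $\av\cdot'$ be the boundary system after $e$ is found closed. Put $m=\sigma_u\av{\sigma_x}'$, and let $I=I_x(F)$ in this system. The system before the query is $\av\cdot'$ reweighted by $1+t\sigma_u\sigma_x$. Therefore (a) reads
$$0=\av{F\,(1+t\sigma_u\sigma_x)}'=(1+tm)\av F'+t\sigma_u(1-m^2)I.$$
If $e$ is closed, \eqref{eq:increment} equals $F-\alpha(1+\sigma_u\sigma_x)$. This has mean zero when
$$\alpha=\frac{\av F'}{1+m}=-t\sigma_uI\,\frac{1-m}{1+tm}.$$
By (b), the function $F$ is dominated by the vector $a$ of Lemma \ref{lem:max}. That lemma and \eqref{eq:dom} give
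$$|\alpha|\leq t\cdot\frac{1-t|m|}{1+|m|}\cdot\frac{1+|m|}{1-t|m|}=t.$$
Thus, if $e$ is closed, $b_x$ changes by at most $t$ and $x$ gains a neutral edge. If $e$ is open, only the constant changes. In both cases (b) is preserved.

\medskip\noindent{\em Seeds.} Suppose that the $i$-th seed $x_i$ has been chosen. The field is zero, so by (a) the mean of $F$ given $\sigma_{x_i}$ is $w_i\sigma_{x_i}$, where $w_i=I_{x_i}(F)$. We replace $F$ by $F-w_i\sigma_{x_i}$, which preserves (a) and (b) once the spin is revealed. At this moment $F$ is dominated by $\kappa\one+j$. By \eqref{eq:dom} and parts (i) and (ii) of Lemma \ref{lem:green}, we have $|w_i|\leq1+t\leq2$.

\medskip\noindent{\em The end of the exploration.} The final field is zero, so (a) and \eqref{eq:F} force $F=f-\E_\mu[f\mid\F]+\sum_{y\in U}b_y\sigma_y$. The terms added in \eqref{eq:increment} have mean zero under $\PP_\nu$ given $Y_s$. For general $\Lambda>0$, apply the construction to $\kappa f/\Lambda$ and multiply by $\Lambda/\kappa$. If $\Lambda=0$, take all coefficients to be zero. We obtain
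\begin{equation}\label{eq:repr}
\E_\nu\big[f-\E_\mu[f\mid Y_s]\big]=\E_\nu\big[f-\E_\mu[f\mid\F]\big]+\E_\nu\Big[\sum_iw_i\sigma_{x_i}+\sum_{y\in U}b_y\sigma_y\Big],
\end{equation}
where now $|w_i|\leq4\Lambda/s$ and $|b_y|\leq2\Lambda j_y/s$, by \eqref{eq:kappa}.

Let $\G$ be generated by $Y_s$, all the rings and all the marks. Call a cluster {\em free} if it has no ring by time $s$. Given $\G$, the only unknown spins are those of the free clusters, and under $\PP_\mu$ they are independent and uniform. List the free clusters, beginning with those of the seeds in the order of exploration and continuing with those in $U$. This list is $\G$-measurable. Let $\tau_1,\tau_2,\ldots$ be their spins.

The last bracket in \eqref{eq:repr} has the form $\sum_ig_i\tau_i$. Here $g_i$ is determined by $\G$ and $\tau_1,\ldots,\tau_{i-1}$, and $\sum_ig_i^2\leq16\Lambda^2X/s^2$. Put $\bar\tau_i=\E_\nu[\tau_i\mid\G,\tau_1,\ldots,\tau_{i-1}]$. The chain rule and Pinsker's inequality give
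$$\E_\nu\sum_i\bar\tau_i^2\leq2\big(H-\Ent(\G)\big)\leq2D.$$
Since $\E_\nu\sum_ig_i\tau_i=\E_\nu\sum_ig_i\bar\tau_i$, the theorem follows from Cauchy-Schwarz. \qed

\subsection{The explored volume: Proof of Theorem \ref{thm:volume}}

We need two elementary facts. First, $\log\cosh z\geq\frac13\min\{z,z^2\}$ for $z\geq0$. Second, in the Edwards-Sokal coupling of a system with zero field,
\begin{equation}\label{eq:cosh}
\E\prod_\C\cosh\Big(\sum_{y\in\C}a_y\Big)=\av{e^{a\cdot\sigma}}.
\end{equation}
Let $\C_{\max}$ be a largest cluster of $\omega$, and put $W=\sum_\C|\C|\min\{1,\theta^2|\C|\}$.

\begin{lemma}\label{lem:static}
For every $\theta\in(0,1)$,
$$\E_\mu\exp\Big(\frac{\theta^3}6\big(|\C_{\max}|+W-C\theta n\big)\Big)\leq2.$$
\end{lemma}

\pf{Proof} By \eqref{eq:cosh} and Lemma \ref{lem:mgf}, $\E_\mu\cosh(\theta^3|\C_{\max}|)\leq e^{Cn\theta^4}$. So $R_1=\theta^3(|\C_{\max}|-C\theta n)$ satisfies $\E_\mu e^{R_1}\leq2$.

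Reveal the clusters in the order of their first vertices, until their union $B$ has at least $\theta n$ vertices. Then $|B|\leq\theta n+|\C_{\max}|$. Given $B$, the other clusters are those of the system on $V\setminus B$ with parameter $\beta$ and zero field. Let $W'$ be their contribution to $W$. By \eqref{eq:cosh} with $a=\theta^2\one$, Lemma \ref{lem:mgf} and Lemma \ref{lem:green}(iv),
$$\E_\mu\big[e^{\theta^2W'/3}\mid B\big]\leq e^{C\theta^3n}.$$
So $R_2=\theta^2(W'-C\theta n)/3$ satisfies $\E_\mu e^{R_2}\leq1$ for a suitable $C$. Since $W\leq|B|+W'$, the exponent in the lemma is at most $R_1/3+\theta R_2/2$ when its constant is large enough. H\"older's inequality finishes the proof. \qed

\pf{Proof of Theorem \ref{thm:volume}} Write $A\preceq B$ if $\E_\nu(A-B)_+\leq CH/\theta^3$. Such relations can be added and chained a bounded number of times. Since $H\geq1/8$, each of the following implies $A\preceq B$.
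\begin{itemize}
\item $\E_\mu e^{z(A-B)}\leq2$ for some $z\geq\theta^3/6$. This is Lemma \ref{lem:DV}(iii).
\item $A-B\leq Cn^2$ always, and $\PP_\nu(A>B)\leq n^{-2}$.
\end{itemize}
By Lemma \ref{lem:static}, $|\C_{\max}|+W\preceq C\theta n$. We must show that $X\preceq C\theta n$. Recall that $\theta\leq n^{-1/16}$.

\medskip\noindent{\em Step 1: the clusters that ring early.} Let $K_0$ be the union of the clusters that are not free, and let $N(\C)$ be the total number of rings in $\C$. Given $\sigma$, explore the cluster of a vertex $x$ one vertex at a time. The number of new rings found at each vertex is stochastically dominated by a Poisson variable of mean $4$, since $2\beta d\leq4$. So the probability that this cluster has exactly $k$ vertices and more than $7k+4\log n$ rings is at most $e^{4(e-1)k-7k}n^{-4}\leq n^{-4}$. With $\PP_\nu$-probability at least $1-n^{-2}$, therefore,
\begin{equation}\label{eq:rings}
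N(\C)\leq7|\C|+4\log n\quad\text{for every cluster }\C.
\end{equation}

Given $\sigma$ and the number of rings on each edge, the ring times are independent and uniform. So the clusters belong to $K_0$ independently, each with probability at most $\min\{1,sN(\C)\}$. Put
$$Z=\sum_{|\C|<1/s}|\C|\one\{\C\subset K_0\},\qquad Z'=2\sum_{|\C|<1/s}|\C|\min\{1,sN(\C)\}.$$
Since $e^z\leq1+2z$ on $[0,1]$, we have $\E_\mu e^{s(Z-Z')}\leq1$. With \eqref{eq:rings} this gives $Z\preceq Z'\preceq14W+8sn\log n$. Also $|K_0|\leq Z+W$ and $s\log n\leq C\theta$. Hence $|K_0|\preceq C\theta n$.

Let $K_1$ be the set $K$ at the first moment when there is no active edge and $|K|\geq\theta n$. It does not depend on the marks, and
$$|K_1|\leq|K_0|+\theta n+|\C_{\max}|\preceq C\theta n.$$

\medskip\noindent{\em Step 2: the clusters added by marks.} Consider the $i$-th look at a mark. If the edge is unmarked, let $Z_i=0$. Otherwise let $Z_i=\min\{|\C|,\theta^{-3}\}$, where $\C$ is the cluster of the new seed. The value of $Z_i$ is known before the next look.

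At each look the field is zero and $|K|\geq\theta n$. By parts (i) and (iv) of Lemma \ref{lem:green}, the cluster of any vertex of $U$ then has mean size at most $C\theta^{-1}\log n$ under $\PP_\mu$, given the history. So the conditional mean of $Z_i$ is at most $C\theta^{1/4}(\log n)/d$, which is at most $1/(4d)$ for $n\geq n_0$. It follows that $e^{\theta^3(Z_i-1/(2d))}$ has conditional mean at most $1$. The number of looks is at most $d|K|$, for the final $K$. By optional stopping,
$$\E_\mu\exp\Big(\theta^3\Big(\sum_iZ_i-|K|/2\Big)\Big)\leq1.$$
A cluster with $k$ vertices has at least $k-1$ rings. So the $\PP_\nu$-probability that some free cluster has more than $\theta^{-3}$ vertices is at most $ne^{1-1/\theta}\leq n^{-2}$. Consequently
$$|K|-|K_1|\preceq\sum_iZ_i\preceq|K|/2,$$
and therefore $|K|\preceq2|K_1|\preceq C\theta n$.

\medskip\noindent{\em Step 3: the unexplored clusters.} Put $L=\theta^{-3/2}$. The final set $K$ consists of the vertices that can be reached from $K_1$ along open or marked edges. Condition on $\sigma$ and the rings, and fix a cluster $\C$ disjoint from $K_1$. Let $K'$ be the set of vertices that can be reached in this way without entering $\C$. It does not depend on the marks of the edges that touch $\C$.

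If $\C\subset U$ and $j(\C)>L$, then $K=K'$, there are more than $L/t\geq2dL/3$ edges between $\C$ and $K'$, and none of them is marked. Hence
$$\PP_\nu\big(j(\C)>L\text{ for some }\C\subset U\big)\leq n\exp\big(-\tfrac23\theta^{-1/4}\big)\leq n^{-2}.$$
On the other hand, \eqref{eq:cosh} with $a=j/L$, Lemma \ref{lem:mgf} and Lemma \ref{lem:green}(ii) give
$$\E_\mu\Big[\exp\Big(\frac{\theta^3}3\sum_{\C\subset U}j(\C)^2\one\{j(\C)\leq L\}\Big)\ \Big|\ \F\Big]\leq e^{6\theta^3|K|}.$$
We always have $\sum_{\C\subset U}j(\C)^2\leq(3n/2)^2$. Together these bounds show that $\sum_{\C\subset U}j(\C)^2\preceq18|K|$. Thus $X\preceq19|K|\preceq C\theta n$. \qed

\section{The upper bound on the mixing time}

Let $\mathcal{I}$ be the set of the $nd$ pairs $i=(e,\pm)$ with $e\in E$. Let $\one_i(\sigma)$ be the indicator that both endpoints of $e$ have the given sign. For $g,g'\in\mathbb{R}^{\mathcal I}$ put
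$$(g,g')=\frac1d\sum_ig_ig'_i,\qquad\|g\|_r^r=\frac1d\sum_i|g_i|^r,$$
so that $\mathcal I$ has total mass $n$. Define
$$\Delta_s(i)=\E_\nu[\one_i\mid Y_s]-\E_\mu[\one_i\mid Y_s],\qquad S(s)=\E_\nu\|\Delta_s\|_2^2.$$

\begin{lemma}\label{lem:derivative}
The function $s\mapsto H_s$ is absolutely continuous, and $-\frac{d}{ds}H_s\leq CS(s)$ almost everywhere.
\end{lemma}

\begin{theorem}\label{thm:S}
Assume that $n\geq n_0$ and $H\geq1/8$, and put $\delta=D/H$. For $s\in(0,1)$,
\begin{enumerate}
\item[(i)] $S(s)\leq C\sqrt{nH}$,
\item[(ii)] $S(s)\leq CH_s+\dfrac{CH}s\big(\delta^{1/4}s^{-1/8}+s^{1/6}\big)$, provided that $s\leq n^{-1/8}$,
\item[(iii)] $S(s)\leq CH_s+\dfrac{CH}s(\delta/s)^{1/3}$.
\end{enumerate}
\end{theorem}

We first deduce the upper bound from these two statements.

\pf{Proof of Theorem \ref{thm:entropy}} Let $s_1=n^{-1/8}$ and $0<s_0\leq s_1$. In Lemma \ref{lem:derivative}, bound $S(s)$ by part (i) of Theorem \ref{thm:S} on $(0,s_0)$, by part (ii) on $(s_0,s_1)$ and by part (iii) on $(s_1,1)$. This gives an inequality of the form $-\frac{d}{ds}H_s\leq CH_s+R(s)$ with $R\geq0$. By Gronwall's inequality, $H\leq e^C(H_1+\int_0^1R(s)\,ds)$. Evaluate the integral, use $H_1\leq D$ and divide by $H$. We get
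$$1\leq C\Big(\delta+s_0\sqrt{n/H}+\delta^{1/4}s_0^{-1/8}+s_1^{1/6}+(\delta/s_1)^{1/3}\Big).$$
With this constant $C$, choose $s_0=\min\{s_1,\sqrt{H/n}/(4C)\}$, and take $n_0$ so large that $Cs_1^{1/6}\leq1/4$. Then the three terms that involve $\delta$ sum to at least $1/(2C)$. Therefore
$$\delta\geq c\min\{\sqrt{s_0},s_1\}\geq c\min\big\{(H/n)^{1/4},n^{-1/8}\big\}.$$
The theorem follows from \eqref{eq:DH}. \qed

\pf{Proof of part (i) of Theorem \ref{thm:expander}} If $n<n_0$, then from any state $\omega$ is empty with probability at least $e^{-2n_0}$, so $\Tm\leq C$. Let $n\geq n_0$, fix a starting state $\sigma$, and put $x_k=\KL(P^k(\sigma,\cdot)\,\|\,\mu)$. This sequence is nonincreasing, and $x_0\leq n\log2+\beta dn\leq3n$.

As long as $x_k\geq\sqrt n$, Theorem \ref{thm:entropy} gives $x_{k+1}\leq(1-cn^{-1/8})x_k$. This stage lasts $O(n^{1/8}\log n)$ steps. When $1/8\leq x_k\leq\sqrt n$, the theorem gives
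$$x_{k+1}^{-1/4}\geq x_k^{-1/4}\Big(1+\frac c4(x_k/n)^{1/4}\Big)=x_k^{-1/4}+\frac c4n^{-1/4}.$$
So $x_k<1/8$ after $O(n^{1/4})$ further steps. By Pinsker's inequality the total variation distance is then at most $1/4$. \qed

\pf{Proof of Lemma \ref{lem:derivative}} The process $(Y_s)$ is a point process with labels in $\mathcal I$. In its own filtration, label $i$ has intensity $2\beta\nu_i$ under $\PP_\nu$ and $2\beta\mu_i$ under $\PP_\mu$, where $\nu_i=\E_\nu[\one_i\mid Y_{s-}]$ and $\mu_i=\E_\mu[\one_i\mid Y_{s-}]$. The log-likelihood ratio jumps by $\log(\nu_i/\mu_i)$ at a point with label $i$, and has derivative $-2\beta\sum_i(\nu_i-\mu_i)$ between points. Taking expectations under $\PP_\nu$ gives
$$-\frac{d}{ds}H_s=2\beta\,\E_\nu\sum_i\Big(\nu_i\log\frac{\nu_i}{\mu_i}-\nu_i+\mu_i\Big)\leq\frac4d\,\E_\nu\sum_i\frac{(\nu_i-\mu_i)^2}{\mu_i}.$$
Here we omit the labels that contradict a known spin, for which $\nu_i=\mu_i=0$. Under $\PP_\mu$, an unknown spin takes each value with probability at least $(1+e^4)^{-1}$, given $Y_{s-}$ and all the other spins. So the remaining labels have $\mu_i\geq(1+e^4)^{-2}$. \qed

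\pf{Proof of Theorem \ref{thm:S}} Write $\Delta=\Delta_s$. For a bounded $g\in\mathbb{R}^{\mathcal I}$ determined by $Y_s$, let $f_g=\frac1d\sum_ig_i\one_i$. Then
\begin{equation}\label{eq:fg}
\E_\nu\big[f_g-\E_\mu[f_g\mid Y_s]\big]=\E_\nu(g,\Delta).
\end{equation}
The function $f_g$ is dominated by $a$, where $a_y$ is the average of $|g_i|$ over the $2d$ labels whose edge contains $y$. We have $\max_ya_y\leq\max_i|g_i|$, and $\sum_ya_y^r\leq\|g\|_r^r$ for $r\geq1$ by Jensen's inequality. Recall that under $\PP_\mu$, given $Y_s$, the unknown spins form a system with $\kappa\geq s/2$.

Take $g_i=z\Delta(i)^3$ with $z>0$. Lemma \ref{lem:DV}(i) and Lemma \ref{lem:mgf} give
$$z\,\E_\nu\|\Delta\|_4^4\leq H+Cz^{4/3}\,\E_\nu\|\Delta\|_4^4.$$
Choosing a small constant $z$, we obtain
\begin{equation}\label{eq:fourth}
\E_\nu\|\Delta\|_2^4\leq n\,\E_\nu\|\Delta\|_4^4\leq CnH.
\end{equation}
This proves (i).

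Next let $\eps\in(0,1]$, and let $g$ be the restriction of $\Delta$ to a set of at most $\eps nd$ labels, determined by $Y_s$. Then $(g,\Delta)=\|g\|_2^2$ and $\|g\|_1^2\leq\eps n\|g\|_2^2$. By Lemma \ref{lem:mgf} and Lemma \ref{lem:green}(iii), we may apply Lemma \ref{lem:DV}(ii) to \eqref{eq:fg} with $B=C(1+\eps/s)\|g\|_2^2$. This yields
\begin{equation}\label{eq:sparse}
\E_\nu\|g\|_2^2\leq CH_s(1+\eps/s).
\end{equation}
The case $\eps=1$ shows that
\begin{equation}\label{eq:crude}
S(s)\leq CH/s.
\end{equation}

Let $\mathcal A$ be the event that $\|\Delta\|_2^2\leq ns/\eps$, and put $\Lambda=\one_{\mathcal A}\|\Delta\|_2/\sqrt{\eps n}$. By the definition of $\mathcal A$ and by \eqref{eq:crude},
\begin{equation}\label{eq:Lambda}
\Lambda^2\leq\frac s{\eps^2},\qquad\E_\nu\Lambda^2\leq\frac{CH}{\eps ns}.
\end{equation}
By \eqref{eq:fourth}, the complement of $\mathcal A$ contributes at most $C\eps H/s$ to $S(s)$. On $\mathcal A$, at most $\eps nd$ labels have $|\Delta(i)|>\Lambda$, and we bound their contribution by \eqref{eq:sparse}. The other labels contribute at most $\Lambda\|\Delta\|_1$. Thus
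\begin{equation}\label{eq:split}
S(s)\leq CH_s+\frac{C\eps H}s+\E_\nu\big[\Lambda\|\Delta\|_1\big].
\end{equation}
The last term equals \eqref{eq:fg} for $g=\Lambda\,{\rm sign}(\Delta)$. For this $g$ the function $f_g$ is dominated by $\Lambda\one$, so Theorem \ref{thm:transfer} applies.

In the full exploration $\F$ determines $\sigma$, and $X=n$. With \eqref{eq:Lambda} we get
\begin{equation}\label{eq:full}
S(s)\leq CH_s+\frac{CH}s\Big(\eps+\sqrt{\frac\delta{\eps s}}\Big).
\end{equation}

Now let $s\leq n^{-1/8}$ and use the partial exploration, with $\theta=\sqrt s$. It ends with $|K|\geq\theta n$. By Lemma \ref{lem:mgf} and Lemma \ref{lem:green}(iv), we may apply Lemma \ref{lem:DV}(ii) with $B=C\Lambda^2n/\theta$. This gives
$$\E_\nu\big[f_g-\E_\mu[f_g\mid\F]\big]\leq C\sqrt{\frac{Hn}\theta\,\E_\nu\Lambda^2}\leq\frac{CH}s\sqrt{\frac\theta\eps}.$$
By Theorem \ref{thm:volume} and \eqref{eq:Lambda},
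$$\E_\nu[\Lambda^2X]\leq C\theta n\,\E_\nu\Lambda^2+\frac s{\eps^2}\cdot\frac{CH}{\theta^3}\leq\frac{CH}{\eps^2\theta}.$$
Theorem \ref{thm:transfer} and \eqref{eq:split} therefore give
\begin{equation}\label{eq:partial}
S(s)\leq CH_s+\frac{CH}s\Big(\eps+\sqrt{\frac\theta\eps}+\frac1\eps\sqrt{\frac\delta\theta}\Big).
\end{equation}
For (ii), take $\eps=(\delta/\theta)^{1/4}+\theta^{1/3}$ in \eqref{eq:partial}. For (iii), take $\eps=(\delta/s)^{1/3}$ in \eqref{eq:full}, or let $\eps\to0$ if $\delta=0$. If either choice exceeds $1$, the required bound follows from \eqref{eq:crude} instead. \qed

\section{The lower bound on the mixing time}

\pf{Proof of part (ii) of Theorem \ref{thm:expander}} In the Edwards-Sokal coupling, $Pf=\E_\mu[\,\E_\mu[f\mid\omega]\mid\sigma]$. So the Dirichlet form of $f$ is $\E_\mu\Var(f\mid\omega)$, and
$$\Tr\geq\frac{\Var_\mu(M^2)}{\E_\mu\Var(M^2\mid\omega)}.$$
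Given $\omega$, the magnetization is the sum of the cluster sizes with independent uniform signs. Hence
$$\Var(M^2\mid\omega)=2\sum_{\C\neq\C'}|\C|^2|\C'|^2,$$
where the sum is over ordered pairs. We must show that its mean is at most $Cn^{11/4}$.

Take $\theta=n^{-1/4}$ in Lemma \ref{lem:static}, so that $W=\sum_\C|\C|\min\{1,|\C|/\sqrt n\}$. The lemma bounds an exponential moment of $n^{-3/4}W$, and so $\E_\mu W^2\leq Cn^{3/2}$. The pairs in which both clusters have fewer than $\sqrt n$ vertices contribute at most $nW^2$ to the sum. This has mean at most $Cn^{5/2}$.

Given that a set $\C$ is a cluster, the other clusters are those of the system on $V\setminus\C$ with parameter $\beta$ and zero field. By parts (i) and (iv) of Lemma \ref{lem:green}, the conditional mean of $\sum_{\C'\neq\C}|\C'|^2$ is
$$\sum_{x,y\notin\C}\av{\sigma_x\sigma_y}\leq\frac{Cn^2}{|\C|}.$$
So the remaining pairs have mean contribution at most
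$$Cn^2\,\E_\mu\sum_{|\C|\geq\sqrt n}|\C|\leq Cn^2\,\E_\mu W\leq Cn^{11/4}.$$ \qed

\pf{Proof of Theorem \ref{thm:random}} By Friedman's theorem \cite{F}, for each $\eps>0$ the second adjacency eigenvalue of $G$ is at most $2\sqrt{d-1}+\eps$ with probability tending to $1$. So $G$ is a $\frac1{20}$-expander with probability tending to $1$, and Theorem \ref{thm:expander} applies.

Prodromidis and Sly \cite[Theorem 1.1]{PS2} proved the following for fixed $d\geq3$ and $\beta=\beta_c$. The expected Kolmogorov distance between the law of $n^{-3/4}M$ given $G$ and the law with density proportional to
$$\exp\Big(-\frac{(d-1)(d-2)}{12d^2}\,y^4\Big)$$
tends to $0$. Hence, with probability tending to $1$, both $\mu(|M|\leq n^{3/4})$ and $\mu(|M|\geq2n^{3/4})$ exceed a positive constant depending only on $d$. On this event $\Var_\mu(M^2)\geq c(d)\,n^3$ for some $c(d)>0$.

Theorem \ref{thm:expander} now gives $\Tr=\Omega(n^{1/4})$ and $\Tm=O(n^{1/4})$. The other two bounds follow from the inequality $\Tm\geq(\Tr-1)\log2$ \cite[Theorem 12.5]{LP}. \qed

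\end{document}
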